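\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Gi}{G_{\mathrm{in}}}
\newcommand{\Go}{G_{\mathrm{out}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{remark}[thm]{REMARK}
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{prop}[thm]{PROPOSITION}
\numberwithin{equation}{section}

\begin{document}
\title[Stabilization of wave maps from a circle to a manifold]{Topology is the only obstruction to the stabilization of wave maps from a circle to a manifold}
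\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Coron, Krieger and Xiang showed that $2\pi$ is the energy threshold for uniform feedback stabilization of wave maps from a circle to a round sphere. We find the threshold for every closed target $N$. It equals $\ell_*^2/2\pi$, where $\ell_*$ is a min-max width of the loop space of $N$. Below this level, a stationary Lipschitz feedback supported in an arbitrarily small arc stabilizes all null-homotopic states exponentially, even in the presence of stable closed geodesics. At this level, no time-varying Lipschitz feedback stabilizes uniformly, whatever its support. Global stabilization is possible if and only if $N$ is aspherical. The same results hold for the harmonic map heat flow.
\end{abstract}
\maketitle

\section{Introduction}

The control theory of wave maps on a circle was initiated by Krieger and Xiang \cite{KX} and developed by Coron, Krieger and Xiang \cite{CKX,CKX2}. For open-loop controls the answer is topological: by \cite{CKX2}, a localized force can join two states exactly when they are homotopic. In the {\it stabilization} problem the force has to be a continuous function of the present state. There the range of energies that can be handled was determined for round spheres, where damping turns out to be optimal. In this paper we solve the stabilization problem for all closed targets, and find that:
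\begin{itemize}
\item The threshold is the first energy at which the space of loops can no longer be deformed into the constant loops. It can be arbitrarily larger than the threshold for damping.
\item A stationary feedback acting on a small arc reaches the same threshold as time-varying feedbacks acting on the whole circle.
\item Global stabilizability depends only on the homotopy groups of the target, and not on its metric.
\end{itemize}

Let $N$ be a smooth closed connected Riemannian manifold of positive dimension, isometrically embedded in $\R^D$. We write $P(y)$ for the orthogonal projection onto $T_yN$, $A$ for the second fundamental form and $\rho$ for the injectivity radius. On $\Sph^1=\R/2\pi\Z$ the controlled wave maps equation is $D_t\phi_t-D_x\phi_x=P(\phi)f$, that is,
\begin{equation}\label{eq:wm}
\phi_{tt}-\phi_{xx}=A(\phi)(\phi_+,\phi_-)+P(\phi)f,\qquad \phi_\pm:=\phi_t\pm\phi_x .
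\end{equation}
The state $\phi[t]=(\phi,\phi_t)(t,\cdot)$ belongs to the set $\HH$ of pairs $(\phi,v)\in H^1\times L^2(\Sph^1)$ with values in $TN$. We give $\HH$ the distance of $H^1\times L^2$. The energy is
\[
E(\phi,v):=\int_{\Sph^1}\big(|\phi_x|^2+|v|^2\big)\,dx .
\]
It can tend to zero only if $\phi$ is null-homotopic. We denote by $\HH_0$ the set of null-homotopic states, and put $\HH_0(e):=\HH_0\cap\{E\le e\}$. Throughout, $\omega\subset\Sph^1$ is a nonempty open set, and $a\geq0$ is a nonzero smooth function supported in $\omega$.

We use the feedback laws and the notion of stability of \cite{CKX}.

\begin{defn}
A feedback law $F:[0,\infty)\times\HH\to L^2(\Sph^1;\R^D)$ is {\bf admissible} if it is measurable in $t$ and if, on each set $\{E\le M\}$, it is bounded and Lipschitz in the state, uniformly in $t$. It is {\bf stationary} if it does not depend on $t$. It {\bf stabilizes} $\HH_0(e)$ if the solutions of \eqref{eq:wm} with $f=F(t,\phi[t])$ and $\phi[0]\in\HH_0(e)$ are global and satisfy
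\[
E(\phi[t])\le \mathfrak h\big(E(\phi[0]),t\big),\quad\forall t\ge0,
\]
for one $\mathcal{KL}$ function $\mathfrak h$. This means that $\mathfrak h$ is continuous, increases from $0$ in its first variable, and decreases to $0$ in its second.
\end{defn}

The closest earlier results are the following.

\begin{prop}[\cite{KX,CKX,CKX2}]\label{prop:known}\

(i) If $N=\Sph^k$ and $e<2\pi$, the damping $F=-a\phi_t$ stabilizes $\HH_0(e)$ exponentially \cite{KX}.

(ii) If $N=\Sph^k$ with $k\ge2$, no admissible feedback law stabilizes $\HH_0(2\pi)$ \cite{CKX}.

(iii) If $N$ is orientable and its sectional curvature is negative along a closed geodesic, then this geodesic attracts, up to rotation, all nearby solutions of the damped equation \cite{CKX2}.
\end{prop}

On a round sphere the number $2\pi$ plays two roles. It is the energy of the first closed geodesic, and it is the energy needed to sweep out the sphere by loops. For other targets these levels differ, and by (iii) damping may trap an open set of null-homotopic states. The question of feedback laws with a large basin of attraction, raised in \cite{CKX}, thus takes the following form.

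\smallskip
{\bf (Q1)} Given $N$, for which $e$ can $\HH_0(e)$ be stabilized? Can a continuous localized feedback carry all solutions past a closed geodesic?

{\bf (Q2)} For which $N$ can all of $\HH_0$ be stabilized?
\smallskip

The answers involve a min-max quantity in the tradition of Lyusternik and Fet \cite{LF}.

\begin{defn}
A {\bf family} is a continuous map $u:Z\times\Sph^1\to N$, with $Z$ a compact metric space, such that every loop $u(z,\cdot)$ is null-homotopic. It is {\bf essential} if it is not homotopic to a map that depends on $z$ only. The {\bf width} of $N$ is
\[
\ell_*:=\inf\Big\{\sup_{z\in Z}\operatorname{length}u(z,\cdot):\ u\text{ is an essential family}\Big\},
\]
with $\ell_*=\infty$ if there is no such family.
\end{defn}

The first theorem answers (Q1).

\begin{thm}[Sharp threshold]\label{THM-threshold}
For every $e>0$ the following are equivalent.

(i) $2\pi e<\ell_*^2$.

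(ii) Some admissible feedback law, possibly time-varying and with arbitrary support, stabilizes $\HH_0(e)$.

(iii) There are a stationary admissible feedback law supported in $\omega$ and constants $C,\nu>0$ such that every solution starting in $\HH_0(e)$ is global and satisfies
\begin{equation}\label{eq:decay}
E(\phi[t])\le C\exp(-\nu t)\,E(\phi[0]),\quad\forall t\ge0 .
\end{equation}
\end{thm}

The second answers (Q2). Recall that $N$ is {\it aspherical} if $\pi_j(N)=0$ for all $j\ge2$.

\begin{thm}[Global stabilization]\label{THM-global}
If $N$ is aspherical, a single stationary admissible feedback law supported in $\omega$ gives \eqref{eq:decay} on $\HH_0(e)$ for every $e$, with $C=C(e)$ and with $\nu$ independent of $e$. If $N$ is not aspherical and $e$ is large, no admissible feedback law stabilizes $\HH_0(e)$.
\end{thm}

For instance, every metric on a torus, or on a surface other than $\Sph^2$ and $\R P^2$, gives a globally stabilizable equation. Since \eqref{eq:decay} makes $\|\phi_t\|_{L^2}$ integrable in time, each of these solutions converges to a constant map.

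\begin{remark}
For the round sphere $\Sph^k$, $k\ge2$, one has $\ell_*=2\pi$, and we recover the threshold of Proposition \ref{prop:known}. The width is monotone in the metric. Replace the round metric near a pole by $dr^2+\varphi(r)^2d\theta^2$, with $\varphi\ge\sin r$ and $\varphi=\eps$ on $[\eps/2,3\eps/4]$. The new metric has closed geodesics of length $2\pi\eps$, so damping fails at energy $2\pi\eps^2$. By Theorem \ref{THM-threshold}, every level $e<2\pi$ can still be stabilized.
\end{remark}

\begin{remark}
In finite dimension there are many topological necessary conditions for stabilizability; see \cite{Coron90,Kv,JM}. The point of Theorem \ref{THM-threshold} is that for wave maps the obstruction discovered in \cite{CKX}, once formulated for a general target, is the only one. Unlike those of \cite{KX,CKX}, our constants come from compactness arguments and are not effective.
\end{remark}

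For the harmonic map heat flow into spheres, the analogue of Proposition \ref{prop:known} (ii) is due to Coron and Xiang \cite[Theorem 1.10]{CX}. Our construction settles this model as well.

\begin{thm}[Heat flow]\label{THM-heat}
Theorems \ref{THM-threshold} and \ref{THM-global} hold for the equation $\phi_t=D_x\phi_x+P(\phi)f$, with states $\phi\in H^1(\Sph^1;N)$ and energy $E(\phi,0)$.
\end{thm}

Our feedback combines damping with a change of the energy functional. This is the energy shaping method of Takegaki and Arimoto \cite{TA}; for the role of Morse theory in it, see \cite{KR}. Two difficulties are specific to our problem. The new energy must have no critical points except the constants, on a large subset of an infinite-dimensional loop space. It must also be realized by a force that vanishes on most of the circle. We meet the first with an engulfing argument in the spirit of Mazur and Stallings \cite{Maz,Sta}. We meet the second by making it slightly profitable for the loop to move all of its length into $\omega$.

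Section \ref{sec:pre} contains facts on well-posedness and on geodesic polygons. In Section \ref{sec:obs} we study the width and prove the obstruction. The feedback is constructed in Section \ref{sec:stab}, where the proofs of Theorems \ref{THM-threshold} and \ref{THM-global} are completed. Section \ref{sec:heat} treats the heat flow.

\section{Some preliminary results}\label{sec:pre}

For spheres, well-posedness of the closed-loop system is proved in \cite{CKX}. The general case is standard, and a proof is given in Appendix \ref{app}.

\begin{prop}\label{prop:wp}
Let $F$ be admissible. Every state in $\HH$ is the initial value of a unique maximal solution $\phi[\cdot]\in C([0,T_*);\HH)$ of the closed-loop system. If $T_*<\infty$, its energy is unbounded. For each $T$, the set of data with $T_*>T$ is open, and on it the solution depends continuously on the data in $C([0,T];\HH)$. Finally, $\phi_\pm$ is absolutely continuous on almost every line $x\pm t=\mathrm{const}$, and
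\begin{equation}\label{eq:transport}
(\partial_t\mp\partial_x)|\phi_\pm|^2=2f\cdot\phi_\pm .
\end{equation}
\end{prop}

We next recall Morse's finite-dimensional model of the loop space \cite[\S16]{Mil}. Here it is convenient to parametrize loops by $\T=\R/\Z$. Let $\cL$ be the set of null-homotopic loops in $H^1(\T;N)$, and let $\cE(\gamma)=\int_0^1|\gamma'|^2$. Then $\operatorname{length}(\gamma)^2\le\cE(\gamma)$, and the loop $\phi(x)=\gamma(x/2\pi)$ has $\cE(\gamma)=2\pi E(\phi,0)$.

Suppose that $q=(q_i)_{i\in\Z/n\Z}\in N^n$ satisfies $d_N(q_i,q_{i+1})<\rho$ for all $i$. Let $\gamma_q$ be the loop with {\it nodes} $\gamma_q(i/n)=q_i$ that is a minimizing geodesic between consecutive nodes. The $q$ for which $\gamma_q$ is null-homotopic form an open set $\cP_n\subset N^n$. The map $q\mapsto\gamma_q$ is continuous from $\cP_n$ to $H^1$, and
\[
\cE_n(q):=\cE(\gamma_q)=n\sum_i d_N(q_i,q_{i+1})^2
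\]
is smooth. We shall use the following facts.
\begin{itemize}
\item The set $\{\cE_n\le c\}$ is compact if $c<n\rho^2$.
\item Every $\gamma\in\cL$ with nodes $q\in\cP_n$ has $\cE(\gamma)\ge\cE_n(q)$.
\item The first variation of $\cE$ at $\gamma_q$ in a direction $\xi$ equals $d\cE_n(q)$ applied to $(\xi(i/n))_i$. In particular, the critical points of $\cE_n$ are closed geodesics.
\end{itemize}
A compact subset of $\cP_n$ is called essential if the family of its loops $\gamma_q$ is essential.

\begin{lem}\label{lem:width}
Let $0<c<n\rho^2$. If $c<\ell_*^2$, then $\{\cE_n\le c\}$ is inessential. If $\{\cE_n\le c\}$ is inessential, then $c\le\ell_*^2$.
\end{lem}

\begin{proof}
The first claim follows from the definition of $\ell_*$. For the second, take a family with lengths at most $\ell$, where $\ell^2<c$. For large $n_1$ it is homotopic to the family of inscribed $n_1$-gons. Their side lengths $d_i$ satisfy $\sum d_i\le\ell$. Reparametrize so that the $i$-th side takes a time proportional to $d_i+\eps$. The energy becomes at most $\ell(\ell+n_1\eps)$, which is less than $c$ for small $\eps$.

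Now each arc $[i/n,(i+1)/n]$ has length less than $\rho$. Replacing a growing initial part of each arc by the minimizing geodesic, we deform the family into one that factors through $\{\cE_n\le c\}$. It is therefore inessential.
\end{proof}

\section{The width as a threshold for uniform asymptotic stabilization}\label{sec:obs}

\subsection{Width and closed geodesics}

A family whose loops have length less than $\rho$ is inessential, since it contracts to $u(z,0)$ along minimizing geodesics. Hence $\ell_*\geq\rho$.

\begin{prop}\label{prop:width}
The width is infinite if and only if $N$ is aspherical. If it is finite, it is the length of a nonconstant null-homotopic closed geodesic.
\end{prop}

\begin{proof}
Let $X$ be the space of continuous null-homotopic loops. Evaluation at $0$ is a fibration $X\to N$, and the constant loops form a section. The fiber $\Omega$ is connected, with $\pi_j(\Omega)=\pi_{j+1}(N)$ for $j\ge1$.

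If $N$ is aspherical, the section is a weak homotopy equivalence. Since $X$ has the homotopy type of a CW complex \cite{Mil59}, it is a homotopy equivalence, and every family is inessential.

Otherwise, choose a nonzero element of some $\pi_j(\Omega)$. Because of the section, it remains nonzero in $\pi_j(X)$. Suppose that the corresponding family over $\Sph^j$ were homotopic to a family of constant loops. Evaluation at $0$ would show that the latter is null-homotopic, which is a contradiction. So the family is essential, and a smooth approximation of it has bounded lengths.

Finally, let $\ell_*<\infty$ and $n\rho^2>\ell_*^2$. If $\ell_*^2$ were a regular value of $\cE_n$, the gradient flow would deform $\{\cE_n\le\ell_*^2+\eps\}$ into $\{\cE_n\le\ell_*^2-\eps\}$. This contradicts Lemma \ref{lem:width}.
\end{proof}

On the round $\Sph^k$, $k\geq2$, a generator of $\pi_{k-1}(\Omega)$ is represented by circles through a point. Together with the proposition, this gives $\ell_*=2\pi$.

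\subsection{Essential families and obstruction to stabilization}

The following argument is that of \cite{CKX}, with essential families in place of maps of nonzero degree.

\begin{proof}[Proof of (ii)$\Rightarrow$(i) in Theorem \ref{THM-threshold}]
Take $n$ with $n\rho^2>2\pi e$. To $q\in\cP_n$ associate the initial state $(\gamma_q(\cdot/2\pi),0)$. If $\cE_n(q)\le2\pi e$, this state lies in $\HH_0(e)$. Hence there is a time $T$ at which all these solutions satisfy $2\pi E<\rho^2$.

By Proposition \ref{prop:wp} and compactness, the same holds for $q\in\{\cE_n\le2\pi e+\eps\}$ if $\eps>0$ is small. The flow on $[0,T]$ is then a homotopy from this set to a family with lengths less than $\rho$. The set is thus inessential, and Lemma \ref{lem:width} gives $2\pi e+\eps\le\ell_*^2$.
\end{proof}

\section{Stabilization below the width by a stationary feedback}\label{sec:stab}

\subsection{The three-step strategy}

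After a rotation we can fix $h\in(0,1)$ such that $a>0$ on $[-2h,3h]$. Put
\[
I:=[0,h],\qquad \chi(x):=\min\{1,\operatorname{dist}(x,I)/h\},\qquad E_\chi:=\int_{\Sph^1}\chi\big(|\phi_x|^2+|v|^2\big)dx .
\]
The construction has three steps.
\begin{itemize}
\item First we allow forces at finitely many arbitrary points of the loop, and modify $\cE$ so that it loses its nonconstant critical points. This is Theorem \ref{thm:A}, the only step that uses the width.
\item Next we place this modified energy on the arc $I$. We penalize $E_\chi$ so that every critical loop is almost constant outside $I$. This is Theorem \ref{thm:B}.
\item Finally we turn the resulting function into a Lyapunov function for a localized feedback, and prove exponential decay. This is Theorem \ref{thm:C}.
\end{itemize}
All cutoff functions below are smooth, with values in $[0,1]$. Let
\[
\cK:=\{(s,\gamma):\gamma\in\cL,\ s\ge\cE(\gamma)\}.
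\]

\begin{defn}
A {\bf profile} is a real function $W(s,\gamma)$ of a number $s$ and a map $\gamma:[0,1)\to\R^D$ with the following properties.
\begin{itemize}
\item[(W1)] For each $M$ there is $n$ such that, for $s<M$, $W$ is a smooth function of $s$ and of $(\gamma(i/n))_{0\le i<n}\in(\R^D)^n$. For $s\le\rho^2$, one has $W=s$.
\item[(W2)] On $\cK$ one has $\partial_sW>0$ and $\beta(s)\le W\le s$, where $\beta$ is continuous, positive on $(0,\infty)$, and tends to $\infty$ at $\infty$.
\end{itemize}
It has {\bf order} $n$ if the same $n$ works for all $M$ and $W=s$ for large $s$. A loop $\gamma\in\cL$ is {\bf critical} for $W$ if it is a critical point of $\gamma\mapsto W(\cE(\gamma),\gamma)$. The profile is {\bf regular up to} $c\in(0,\infty]$ if every critical loop with $W(\cE(\gamma),\gamma)\le c$ is constant.
\end{defn}

\begin{thm}\label{thm:A}
If $0<c<\ell_*^2$, or if $c=\ell_*=\infty$, there is a profile which is regular up to $c$.
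\end{thm}

\begin{thm}\label{thm:B}
Let $W$ be a profile regular up to $c\in(0,\infty]$, and let $\eta>0$. There is a function $G=\cG(E_\chi,E,\phi)$ on $\HH_0$ with the following properties.
\begin{itemize}
\item[(G1)] $\cG$ is smooth on an open subset of $\R^2\times L^2(\Sph^1;\R^D)$ that contains all triples with $0\le E_\chi\le E$. On $\HH_0$, the gradient $g:=\nabla_\phi\cG$ is supported in $I$ and $\alpha_0:=\partial_{E_\chi}\cG\ge0$. The derivative $\alpha_1:=\partial_E\cG$ has a positive lower bound on each $\HH_0(M)$.
\item[(G2)] $\frac12\beta(hE)\le G\le2\pi\exp(8\eta)E+3\eta$. For small $E$, one has $G=hE+\alpha E_\chi$ with a constant $\alpha>0$.
\item[(G3)] Every critical point $\phi$ of $G(\cdot,0)$ with $G(\phi,0)\le c$ is constant.
\end{itemize}
\end{thm}

Given such a $G$, define a state-dependent weight and a feedback law on $\HH_0$ by
\begin{equation}\label{eq:feedback}
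m:=\alpha_1+\alpha_0\chi,\qquad F(\phi,v):=-av+\frac{m_x}{m}\,\phi_x-\frac{g}{2m}.
\end{equation}
On $\HH\setminus\HH_0$ put $F=-av$.

\begin{thm}\label{thm:C}
The stationary feedback law $F$ is admissible and supported in $\omega$. There is $\nu>0$ such that, for every finite $c'\le c$, the solutions starting in $\{G\le c'\}$ are global and satisfy \eqref{eq:decay} with $C=C(c')$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{THM-threshold} and \ref{THM-global}]
In Theorem \ref{THM-threshold}, (iii)$\Rightarrow$(ii) is clear and (ii)$\Rightarrow$(i) has been proved. Assume (i), and choose $\eta>0$ with
\[
c:=2\pi\exp(8\eta)\,e+3\eta<\ell_*^2 .
\]
Theorems \ref{thm:A} and \ref{thm:B} give a function $G$, and $\HH_0(e)\subset\{G\le c\}$ by (G2). Theorem \ref{thm:C} then gives (iii).

If $N$ is aspherical, then $\ell_*=\infty$ by Proposition \ref{prop:width}, and we apply the three theorems with $c=\infty$ and $\eta=1$. Otherwise $\ell_*<\infty$, and Theorem \ref{THM-threshold} excludes large $e$.
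\end{proof}

\subsection{Proof of Theorem \ref{thm:A}: removing the closed geodesics}

The following lemma raises the level up to which a profile is regular, without changing its low levels.

\begin{lem}\label{lem:engulf}
Let $\rho^2\le b<b'<c<\infty$, and let $W$ be a profile of finite order, regular up to $b'$. Assume either that $\ell_*=\infty$, or that $W\equiv s$ and $c<\ell_*^2$. Then there is a profile $W^\sharp$ of finite order, regular up to $c$, such that
\begin{equation}\label{eq:relative}
W^\sharp=W\ \text{ for } s\le b,\qquad \min\{W^\sharp,b\}=\min\{W,b\}\ \text{ on }\cK .
\end{equation}
\end{lem}

\begin{proof}
Choose $c_1\in(c,\ell_*^2)$, and $s_*>c_1+1$ such that $W=s$ for $s\ge s_*$. Let $n$ be a multiple of the order of $W$ with $n\rho^2>s_*$. For every multiple $k$ of $n$, define
\[
w_k(q):=W(\cE_k(q),\gamma_q),\qquad q\in\cP_k .
\]
The set $\{w_k\le c_1+1\}$ lies in $\{\cE_k\le s_*\}$ and is compact. By the first variation formula, $q$ is critical for $w_k$ exactly when $\gamma_q$ is critical for $W$.

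By Sard's theorem we may decrease $c_1$ slightly so that $Y:=\{w_n\le c_1\}$ is a compact manifold with boundary. Under either assumption, $Y$ is inessential. We write $\cC$ for the set of constant polygons. By (W2), the sets $\{w_k\le\eps\}$ form a basis of neighborhoods of $\cC$ in $\cP_k$.

\step{Step 1. From a homotopy to an isotopy.}
Subdivision embeds $Y$ in $\cP_k$. Take a homotopy from $Y$ to a family of constant loops, and sample it at the points $i/k$. By uniform continuity, for large $k$ this gives a homotopy $H_t:Y\to\cP_k$ from the inclusion to a map into $\cC$. Fix such a multiple $k\ge2n+2$ of $n$, and write $w=w_k$.

We first make $H$ stationary near $\cC$. Let $r(q)=(q_0,\dots,q_0)$, which is a retraction onto $\cC$. Following $H_t$ by $r\circ H_{1-t}$, we may assume $H_1=r$. Now follow $H_t$ by $H_{1-t}\circ r$. On $\cC$ the result is a path followed by its reverse. By the homotopy extension property we may therefore assume that $H$ is stationary on $\cC$.

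The tracks of points close to $\cC$ then stay in $\{w<b'\}$. Multiply the time by a cutoff that vanishes near $\cC$ and equals $1$ outside a slightly larger neighborhood, and smooth the result. We obtain a smooth homotopy of the inclusion, stationary near $\cC$, with $H_1(Y)\subset\{w<b'\}$.

Since $\dim\cP_k\ge2\dim Y+2$, general position makes $H$ an isotopy. In detail, let $\kappa$ be a cutoff on $Y$ whose zero set $O$ is a neighborhood of $\cC$ contained in the interior of the stationary region. Add $t\kappa(y)L(1,y)$ to $H_t(y)$, where $L:\R^{1+Dk}\to\R^{Dk}$ is a small linear map, and project back to $N^k$. For $t>0$ and $y\notin O$, varying $L$ makes the conditions
\[
H_t(y)=H_t(y')\quad(y'\ne y),\qquad dH_t(y)\xi=0\quad(|\xi|=1)
\]
transverse. Each has codimension $\dim\cP_k$ and involves at most $2\dim Y+1$ variables. By Sard's theorem neither occurs for almost every $L$, and then every $H_t$ is an embedding.

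The velocity of this isotopy extends to a compactly supported time-dependent vector field on $\cP_k$ \cite[Chapter 8]{Hir}. The velocity vanishes on $O$. By injectivity, the tracks of $Y\setminus\operatorname{int}O$ stay away from $\cC$. So the field can be cut off near $\cC$. Its flow gives a diffeomorphism $\Psi_1$ of $\cP_k$ such that, for some $\eps\in(0,b/2)$,
\[
\Psi_1=\mathrm{id}\ \text{ on }\{w\le2\eps\},\qquad \Psi_1(Y)\subset\{w<b'\}.
\]

\step{Step 2. Engulfing the sublevel set $K:=\{w\le c_1\}$.}
Call the nodes at the points $i/n$ old, and the others new. For $q\in K$, the arcs between consecutive old nodes have length less than $\rho$. The old nodes form a point $\bar q\in Y$, and the excess $\cE_k(q)-\cE_n(\bar q)$ is nonnegative. Let $\nabla'$ be the gradient in the new nodes. On $K$, both the excess and $\nabla'\cE_k$ vanish exactly on $Y$.

Consider the flow of $-\kappa(w)\nabla'\cE_k$, where $\kappa$ is now a cutoff supported in $[\eps,c_1+1]$ and equal to $1$ on $[2\eps,c_1]$. It fixes the old nodes, and it increases neither $w$ nor the excess. For each $\eps'>0$, the excess decreases at a definite rate on the compact part of $K$ where it is at least $\eps'$ and $w\ge2\eps$.

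Hence this flow, at a large time, maps $K$ into any prescribed neighborhood of $Y\cup\{w\le2\eps\}$. We choose the neighborhood $\Psi_1^{-1}(\{w<b'\})$ and call the resulting map $\Psi_2$. Then $\Psi_1\Psi_2$ is the identity on $\{w\le\eps\}$ and maps $K$ into $\{w<b'\}$.

Fix $b<b_1<b_2<b'$. As $w$ has no critical values in $(0,b']$, a truncated gradient flow gives a diffeomorphism $\Psi_3$, supported in $\{w<b'\}$, that maps $\{w\le b_2\}$ into $\{w\le\eps\}$. It preserves $K$ and $\{w<b'\}$. Put
\[
\Psi:=\Psi_3^{-1}\Psi_1\Psi_2\Psi_3,\qquad u:=w\circ\Psi .
\]
Then $\Psi$ is the identity on $\{w\le b_2\}$. So $\{u\le b_2\}=\{w\le b_2\}$, and $u=w$ on this set. Moreover $u<b'$ on $K$. The set $\{u\le b'\}$ is compact, and the only critical points of $u$ in it are those of $\cC$.

\step{Step 3. A new function on polygons.}
Choose $b_2<b_3<b_4<b'$ with $u\le b_3$ on $K$. Choose a smooth function $\vartheta$ with $\vartheta'>0$ such that
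\begin{gather*}
\vartheta(t)=t\ \text{ for } t\le b_1,\qquad \vartheta(t)\le t\ \text{ for }t\le b_2,\\
\vartheta(b_3)\le b_2,\qquad c<\vartheta(b_4)<\vartheta(b')\le c_1 .
\end{gather*}
Let $\zeta$ be a cutoff equal to $1$ on $[0,b_4]$ and to $0$ on $[b',\infty)$, and set
\[
V:=\zeta(u)\big(\vartheta(u)-w\big).
\]
This function has compact support, contained in $\{w\ge b_1\}$. It is nonpositive. Indeed, $\vartheta(u)\le u=w$ on $\{w\le b_2\}$, and $\vartheta(u)\le b_2<w$ on the rest of $K$. Outside $K$ we have $\vartheta(u)\le c_1<w$ wherever $\zeta(u)\neq0$.

The sum $w+V$ is a convex combination of $\vartheta(u)$ and $w$. So $w+V\ge b_1$ on $\{w\ge b_1\}$. A point with $u\ge b_4$ lies outside $K$, and hence has $w+V>c$. On $\{u<b_4\}$ we have $w+V=\vartheta(u)$. Therefore
\begin{equation}\label{eq:nocrit}
\text{every critical point of $w+V$ with $w+V\le c$ lies in $\cC$.}
\end{equation}

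\step{Step 4. Back to loops.}
Choose $\eps_1>0$ such that $d_N(q_i,q_{i+1})^2+\eps_1<\rho^2$ for all $i$ and all $q\in\operatorname{supp}V$. Let $\theta$ be a nonincreasing cutoff, equal to $1$ near $(-\infty,0]$ and to $0$ on $[\eps_1,\infty)$. Let $\theta_1$ be a cutoff equal to $0$ on $(-\infty,b]$ and to $1$ near $[b_1,\infty)$. With $q=(\gamma(i/k))_i$, define
\[
W^\sharp(s,\gamma):=W(s,\gamma)+\theta_1(s)\,\theta\big(s-\cE_k(q)\big)V(q).
\]
The added term is extended by zero to $q\in N^k$, and then to $(\R^D)^k$ by nearest-point projection and a cutoff. It vanishes for $s\le b$ and for large $s$.

Let $(s,\gamma)\in\cK$ with $q\in\operatorname{supp}V$. Then $s\ge\cE_k(q)\ge w(q)\ge b_1$, so $\theta_1=1$ near $s$. Also $W(s,\gamma)=W(s,\gamma_q)\ge w(q)$. Since $V\le0$ and $\theta'\le0$, we get
\[
\partial_sW^\sharp\ge\partial_sW>0,\qquad W\ge W^\sharp\ge w(q)+V(q)\ge b_1 .
\]
Thus $W^\sharp$ is a profile of order $k$ which satisfies \eqref{eq:relative}.

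Let $\gamma$ be critical for $W^\sharp$, with $W^\sharp(\cE(\gamma),\gamma)\le c$. As $\partial_sW^\sharp>0$, it is a geodesic on each arc $[i/k,(i+1)/k]$. We claim that these arcs are shorter than $\rho$. If the added term vanishes at $(\cE(\gamma),\gamma)$, then $W\le c$ there, and so $\cE(\gamma)<s_*<k\rho^2$. Otherwise $q\in\operatorname{supp}V$ and $\cE(\gamma)\le\cE_k(q)+\eps_1$. In that case the squared length of the $i$-th arc is at most $d_N(q_i,q_{i+1})^2+\eps_1/k<\rho^2$.

In both cases $\gamma=\gamma_q$ with $q\in\cP_k$. On such polygons the functional defined by $W^\sharp$ equals $w+V$. By \eqref{eq:nocrit}, $\gamma$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Nonconstant closed geodesics have length at least $2\rho$, so $W_0\equiv s$ is regular up to $2\rho^2$. For finite $c>2\rho^2$ we apply Lemma \ref{lem:engulf} once.

If $c=\ell_*=\infty$, we obtain $W_{j+1}$ from $W_j$ by the lemma with
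\[
(b,b',c)=\big((j+1)\rho^2,(j+2)\rho^2,(j+3)\rho^2\big).
\]
By \eqref{eq:relative} the sequence has a limit $W$, equal to $W_j$ for $s\le(j+1)\rho^2$. On $\cK$,
\[
\min\{W,(j+1)\rho^2\}=\min\{W_j,(j+1)\rho^2\}.
\]
Hence $W\ge\min\{s,\rho^2\}$, and $W\to\infty$ as $s\to\infty$, uniformly on $\cK$. So $W$ is a profile. A critical loop of $W$ with $\cE(\gamma)<(j+1)\rho^2$ is critical for $W_j$ at a level below $(j+1)\rho^2$. It is therefore constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}: moving the loop into the control region}

We glue two functions. The outer one has no critical points, and its sublevel sets are almost as large as this allows. The inner one is a copy of $W$ on $I$, used where $E_\chi$ is very small.

\step{Step 1. The outer function.}
For $\lambda\ge0$ put $m_\lambda=1+\lambda\chi$ and
\[
\mu(\lambda):=\int m_\lambda^{-1},\qquad Q(\lambda):=-\mu'(\lambda)=\int\chi\, m_\lambda^{-2},\qquad R(\lambda):=\frac{Q(\lambda)}{\int m_\lambda^{-2}} .
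\]
Thus $R(\lambda)$ is the ratio $E_\chi/E$ for a loop at rest with $m_\lambda|\phi_x|$ constant and nonzero. We have $\mu(0)=2\pi$ and $\mu(\infty)=h$. Since $\chi^{-1/2}$ is integrable on $\{\chi>0\}$,
\begin{equation}\label{eq:Q}
hR(\lambda)\le Q(\lambda)\le C\lambda^{-3/2}.
\end{equation}

The derivative $R'$ is $-2$ times the covariance of $\chi$ and $\chi/m_\lambda$ for the probability measure proportional to $m_\lambda^{-2}dx$. It is negative, because $\chi/m_\lambda$ is a strictly increasing function of $\chi$. Let $\lambda_0:(0,R(0)]\to[0,\infty)$ be the inverse of $R$, and extend it by zero to $(0,\infty)$. It is continuous, and $\lambda_0(r)\le Cr^{-2/3}$.

From $(1+\lambda R)\int m_\lambda^{-2}=\mu$ we get $R/(1+\lambda R)=-\mu'/\mu$. Also $\log(1+\lambda R)$ vanishes at $\lambda=0$ and at $\lambda=\infty$. Hence
\begin{equation}\label{eq:envelope}
\int_0^{R(0)}\frac{\lambda_0(r)\,dr}{1+r\lambda_0(r)}=-\int_0^\infty\frac{\lambda R'\,d\lambda}{1+\lambda R}=\int_0^\infty\frac{R\,d\lambda}{1+\lambda R}=\log\frac{2\pi}{h}.
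\end{equation}
This identity is what makes the threshold sharp.

Choose a smooth function $\lambda_1$ on $(0,\infty)$ with
\[
\lambda_0(r)+\eta r^{-3/4}\le\lambda_1(r)\le\lambda_0(r)+2\eta r^{-3/4},
\]
and define
\[
\Phi(r):=\exp\int_0^r\frac{\lambda_1(z)\,dz}{1+z\lambda_1(z)},\qquad \Go:=hE\,\Phi(r)+3\eta,\qquad r=\frac{E_\chi}{E}.
\]
The map $\lambda\mapsto\lambda/(1+z\lambda)$ is $1$-Lipschitz, so \eqref{eq:envelope} gives $h\Phi(1)\le2\pi\exp(8\eta)$. Moreover $r\lambda_1(r)$ is bounded on $(0,1]$. For $0<E_\chi\le E$ we thus have
\begin{gather}
hE+3\eta\le\Go\le2\pi\exp(8\eta)E+3\eta,\label{eq:out1}\\
\partial_E\Go=\frac{h\Phi(r)}{1+r\lambda_1(r)}\in[C^{-1},C],\qquad \partial_{E_\chi}\Go=\lambda_1(r)\,\partial_E\Go.\label{eq:out2}
\end{gather}

\step{Step 2. The inner function and the gluing.}
Let $\sigma$ be a nondecreasing cutoff, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\delta_1,\delta_2,\dots\in(0,1]$ be small numbers, to be chosen below. We use a smooth, positive, nonincreasing function $\delta(E)$, constant for $E\le1$, such that
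\begin{equation}\label{eq:delta}
|\delta'|\le\delta^{9/10},\qquad \delta(E)\le\delta_M\ \text{ for }E\ge M-1 .
\end{equation}
Such a function exists for any choice of the $\delta_M$. Indeed, one can take
\[
\delta(E)^{1/10}=\sum_{j\ge0}\eps_j\big(1-\sigma(E-j)\big)
\]
with small $\eps_j>0$ that decay fast enough.

Fix $\psi\in C_c^\infty(0,1)$ with $\psi\ge0$ and $\int\psi=1$. We replace point values by the averages
\[
\phi^\delta(y):=\int_0^1\psi(z)\,\phi(hy+\delta z)\,dz,\qquad y\in[0,1).
\]
With $\delta=\delta(E)$ and $\tau:=E_\chi/\delta$, define
\[
\widetilde W:=W(hE,\phi^{\delta}),\qquad \Gi:=\widetilde W+\eta\tau,\qquad G:=(1-\sigma(\tau))\Gi+\sigma(\tau)\Go .
\]
This is a smooth function of $(E_\chi,E,\phi)$ on the open set where either $E_\chi<\delta(E)$, or $E_\chi$ and $E$ are both positive.

From now on we fix an integer $M\ge1$ and consider states of $\HH_0$ with $M-1\le E\le M$. Constants $C$ may depend on $M$, $W$ and $\eta$, but not on the function $\delta$. Each smallness condition below concerns $\delta_M$ alone.

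Only finitely many nodes $y_i$ occur in $W$ for these states. Writing $\partial_iW$ for the gradient in $\gamma(y_i)$, we have
\begin{equation}\label{eq:g}
g(x)=(1-\sigma)\sum_i\frac1\delta\,\psi\Big(\frac{x-hy_i}{\delta}\Big)\partial_iW,\qquad \|g\|_{L^1}\le C .
\end{equation}
For small $\delta_M$, $g$ is supported in $I$. Since $|\partial_\delta\phi^\delta(y)|\le C\delta^{-1/2}$, \eqref{eq:delta} gives
\begin{equation}\label{eq:dW}
\partial_E\widetilde W=h\,\partial_sW(hE,\phi^\delta)+O(\delta^{2/5}).
\end{equation}

Consider a sequence of such states with $\delta\to0$ and $E_\chi\le2\delta$. Along a subsequence, the loops converge uniformly and weakly in $H^1$ to a loop $\phi$ which is constant outside $I$. Then $\gamma(y):=\phi(hy)$ belongs to $\cL$, the averages converge to $\gamma(y_i)$, and $hE\to s\ge\cE(\gamma)$. So the limit $(s,\gamma)$ lies in $\cK$. Recall also that $\widetilde W=hE$ when $hE\le\rho^2$. By (W2) and \eqref{eq:dW}, if $\delta_M$ is small then
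\begin{equation}\label{eq:in}
C^{-1}\le\partial_E\widetilde W\le C,\qquad \tfrac12\beta(hE)\le\widetilde W\le hE+\eta\qquad\text{whenever }\tau\le2 .
\end{equation}

In particular $\Gi\le\Go$ for $1\le\tau\le2$. The bounds in (G2) follow from \eqref{eq:out1} and \eqref{eq:in}. For small $E$ we have $G=hE+\eta E_\chi/\delta(0)$, which completes (G2). Next, put
\[
B:=\frac{(1-\sigma)\eta+\sigma'\,(\Go-\Gi)}{\delta}\ge0 .
\]
Since $\partial_E\tau=\tau|\delta'|/\delta$, differentiation gives
\begin{equation}\label{eq:alphas}
\alpha_0=B+\sigma\,\partial_{E_\chi}\Go,\qquad \alpha_1=(1-\sigma)\partial_E\widetilde W+\sigma\,\partial_E\Go+B\tau|\delta'| .
\end{equation}
Hence $\alpha_0\ge0$ and $\alpha_1\ge C^{-1}$. This proves (G1).

\step{Step 3. Critical loops are almost constant outside $I$.}
Let $\phi$ be a nonconstant critical point of $G(\cdot,0)$. With $m=\alpha_1+\alpha_0\chi$, it satisfies
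\begin{equation}\label{eq:EL}
\partial_x(m\phi_x)=mA(\phi)(\phi_x,\phi_x)+\tfrac12P(\phi)g .
\end{equation}
Thus $m\phi_x\in W^{1,1}$. As $A$ is normal, $\big|\partial_x|m\phi_x|\big|\le|g|/2$. In particular $|m\phi_x|$ equals a constant $\Theta$ outside $I$.

If $2\pi E\le\rho^2$, then $g=0$. So $\phi$ is a reparametrized closed geodesic of length at most $\rho$, which is impossible.

If $\tau\ge2$, then $g=0$ and $m=\alpha_1m_{\lambda_1(r)}$ by \eqref{eq:out2}. So $|m\phi_x|$ is constant on $\Sph^1$, and $r=R(\lambda_1(r))$. This means $\lambda_1(r)=\lambda_0(r)$, which is false.

Hence $2\pi E>\rho^2$ and $\tau<2$. It follows that $r\le C\delta$, and so $\lambda_1(r)\ge C^{-1}\delta^{-3/4}$ when $\sigma\neq0$. From \eqref{eq:out2}, \eqref{eq:delta} and \eqref{eq:alphas} we deduce
\[
\alpha_0\ge\max\{B,\,C^{-1}\delta^{-3/4}\},\qquad \alpha_1\le C+2B\delta^{9/10}\le C\delta^{3/4}\alpha_0 .
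\]
Thus $\lambda:=\alpha_0/\alpha_1\ge C^{-1}\delta^{-3/4}$. On $I$ we have $\alpha_1|\phi_x|\ge\Theta-\|g\|_{L^1}/2$, while $\int_I|\phi_x|^2\le M$. So $\Theta/\alpha_1\le C$, and \eqref{eq:Q} yields
\[
E_\chi=(\Theta/\alpha_1)^2\,Q(\lambda)\le C\delta^{9/8},\qquad\text{that is,}\qquad \tau\le C\delta^{1/8}.
\]
For small $\delta_M$ this forces $\tau<1$, so that $\sigma=0$ and $B=\eta/\delta$. Then $B\tau|\delta'|\le C\delta^{1/8-1/10}$. By \eqref{eq:dW} and \eqref{eq:alphas},
\begin{equation}\label{eq:alpha1}
\alpha_1=h\,\partial_sW(hE,\phi^\delta)+O(\delta^{1/40}),\qquad G=W(hE,\phi^\delta)+O(\delta^{1/8}).
\end{equation}
In particular $\alpha_1$ and $\Theta$ are bounded by $C$.

\step{Step 4. Passage to the limit.}
We claim that, for $\delta_M$ small, there is no nonconstant critical point with $M-1\le E\le M$ and $G\le c$. This gives (G3).

Otherwise there is a sequence $\phi_j$ of such points, for functions $\delta$ whose values at $E(\phi_j,0)$ tend to $0$. By Step 3, $\lambda\to\infty$, and so
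\begin{equation}\label{eq:outside}
\int_{\Sph^1\setminus I}m|\partial_x\phi_j|^2=\frac{\Theta^2}{\alpha_1}\int_{\Sph^1\setminus I}m_\lambda^{-1}\longrightarrow0 .
\end{equation}
By \eqref{eq:g} and \eqref{eq:EL}, $\partial_x\phi_j$ is bounded in $W^{1,1}(I)$. A subsequence of $\phi_j$ therefore converges strongly in $H^1(\Sph^1)$ to a loop $\phi$ which is constant outside $I$. Put $\gamma(y)=\phi(hy)$. Then $\gamma\in\cL$ and $hE(\phi_j,0)\to\cE(\gamma)$. So $\gamma$ is nonconstant, and $W(\cE(\gamma),\gamma)\le c$ by \eqref{eq:alpha1}.

Let $\xi\in H^1(\T;\R^D)$. Define $\tilde\xi(x)=\xi(x/h)$ on $I$ and $\tilde\xi=\xi(0)$ elsewhere. Criticality of $\phi_j$ gives
\[
2\int m\,\partial_x\phi_j\cdot\partial_x\big(P(\phi_j)\tilde\xi\big)+\int g\cdot P(\phi_j)\tilde\xi=0 .
\]
The contribution of $\Sph^1\setminus I$ tends to zero by \eqref{eq:outside}. Using \eqref{eq:g} and \eqref{eq:alpha1} on $I$, we obtain in the limit
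\[
2\,\partial_sW\int_0^1\gamma'\cdot\big(P(\gamma)\xi\big)'\,dy+\sum_i\partial_iW\cdot\big(P(\gamma)\xi\big)(y_i)=0,
\]
where the derivatives of $W$ are taken at $(\cE(\gamma),\gamma)$. Thus $\gamma$ is critical for $W$. This contradicts regularity up to $c$, and proves Theorem \ref{thm:B}. \qed

\subsection{Proof of Theorem \ref{thm:C}: dissipation of the modified energy}

The feedback \eqref{eq:feedback} is supported in $\omega$, because $m_x$ and $g$ vanish outside $[-h,2h]$. The map $(\phi,v)\mapsto(E_\chi,E,\phi)$ is Lipschitz on $\HH_0(M)$, and its image is relatively compact in $\R^2\times L^2$. By (G1), the quantities $\alpha_0$, $\alpha_1$, $1/\alpha_1$ and $g$ are bounded and Lipschitz on $\HH_0(M)$. Since $\chi'\in L^\infty$ and $\HH_0$ is at positive distance from its complement, $F$ is admissible.

Along a solution in $\HH_0$, \eqref{eq:transport} gives
\[
\frac{dE}{dt}=2\int f\cdot\phi_t,\qquad \frac{dE_\chi}{dt}=2\int(\chi f-\chi'\phi_x)\cdot\phi_t .
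\]
Consequently
\begin{equation}\label{eq:dissip}
\frac{d}{dt}G(\phi[t])=\int\big(2mf-2m_x\phi_x+g\big)\cdot\phi_t=-2\int a\,m\,|\phi_t|^2 .
\end{equation}
By (G2) the energy stays bounded, so the solution is global. Also by (G2), $G$ and $E$ are comparable on $\{G\le c'\}$.

The next lemma now gives \eqref{eq:decay} on $\{G\le c'\}$. The rate can be taken independent of $c'$, because all these solutions enter $\{G\le\min(c,1)\}$ within a bounded time.

\begin{lem}\label{lem:obs}
For every finite $c'\le c$ there is $\kappa>0$ such that every solution starting in $\{G\le c'\}$ satisfies $G(\phi[6\pi])\le(1-\kappa)G(\phi[0])$.
\end{lem}

\begin{proof}
Otherwise, by \eqref{eq:dissip}, there are solutions $\phi_j$ with forces $f_j$ such that
\begin{equation}\label{eq:contra}
\eps_j^2:=G(\phi_j[0])\in(0,c'],\qquad \int_0^{6\pi}\!\!\int_{\Sph^1} a|\partial_t\phi_j|^2=o(\eps_j^2).
\end{equation}
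Then $G(\phi_j[t])/\eps_j^2\to1$ uniformly on $[0,6\pi]$. We pass to subsequences freely. The arcs
\[
\omega_0:=(-2h,3h),\qquad \omega_1:=(2h,2\pi-h)
\]
cover the circle. On $\omega_0$ the function $a$ has a positive lower bound. On $\omega_1$ we have $f_j=-a\,\partial_t\phi_j$, which is $o(\eps_j)$ in $L^2_{t,x}$. Put $J:=(2\pi,4\pi)$.

\step{Case 1: $\eps_j\to\eps>0$.}
The maps $\phi_j$ converge to some $\phi$, uniformly and weakly in $H^1((0,6\pi)\times\Sph^1)$. On $\omega_0$ the limit does not depend on $t$. The right-hand side of \eqref{eq:wm} is bounded in $L^1_{t,x}$. Testing the equation against $\zeta(\phi_j-\phi)$, with $\zeta\in C_c^\infty((0,6\pi)\times\omega_0)$, gives
\begin{equation}\label{eq:equi}
\iint\zeta\Big(|\partial_x(\phi_j-\phi)|^2-|\partial_t(\phi_j-\phi)|^2\Big)\longrightarrow0 .
\end{equation}
By \eqref{eq:contra}, $\phi_j\to\phi$ strongly in $H^1_{\rm loc}((0,6\pi)\times\omega_0)$. In particular $\phi$ is a geodesic on $(2h,3h)$. Extend it to a geodesic $\Gamma(x)$ on $\omega_1$.

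We compare $\phi_j$ with $\Gamma$ by a weak--strong estimate as in \cite{Str}. We use $x$ as the evolution variable, as in \cite{Zua,KX}. Let
\[
p_\pm:=(\phi_j)_\pm\mp\Gamma',\qquad U_j:=|p_+|^2+|p_-|^2+|\phi_j-\Gamma|^2 .
\]
Extend $A(y)$ to $\R^D\times\R^D$ by composing with $P(y)$. Subtracting the equations of $\phi_j$ and $\Gamma$ gives
\[
(\partial_t\mp\partial_x)p_\pm=A(\phi_j)(p_+,p_-)+O(U_j^{1/2})+f_j .
\]
The values of $A(\phi_j)$ are orthogonal to $(\phi_j)_\pm$. Hence
\[
p_\pm\cdot A(\phi_j)(p_+,p_-)=\mp\Gamma'\cdot A(\phi_j)(p_+,p_-)=O(U_j),
\]
and on $(0,6\pi)\times\omega_1$ we obtain
\[
\partial_xU_j\le\partial_t\big(|p_+|^2-|p_-|^2\big)+CU_j+2|f_j|^2 .
\]
Integrate this over $t\in(x-2h,\,6\pi-x+2h)$. The boundary terms have the favorable sign, since $\big||p_+|^2-|p_-|^2\big|\le U_j$. For almost every $x_0\in(2h,3h)$, the integral of $U_j(\cdot,x_0)$ tends to zero. Gronwall's inequality in $x$ then gives $U_j\to0$ in $L^1(J\times(x_0,2\pi-h))$.

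So $\phi$ is independent of $t$ on $J\times\Sph^1$, and $\phi_j[t]\to(\phi,0)$ in $\HH$ for almost every $t\in J$. By continuity of $F$, the state $(\phi,0)$ is a steady state of the closed-loop system. This is exactly \eqref{eq:EL}, so $\phi$ is a critical point of $G(\cdot,0)$. But $G(\phi,0)=\eps^2\in(0,c]$, which contradicts (G3).

\step{Case 2: $\eps_j\to0$.}
By (G2), $m$ is now the fixed function $h+\alpha\chi$, and $g=0$. The maps $u_j:=(\phi_j-\phi_j(0,0))/\eps_j$ have energy bounded above and below on $[0,6\pi]$. They solve
\[
\partial_t^2u_j-\partial_x^2u_j=\frac{m_x}{m}\,\partial_xu_j-a\,\partial_tu_j+O_{L^1}(\eps_j).
\]
They converge, uniformly and weakly in $H^1$, to a solution of $mu_{tt}=(mu_x)_x$ with $u_t=0$ on $\omega_0$. On $\omega_1$ this is the free wave equation, so $u_t=0$ on $J\times\Sph^1$ by d'Alembert's formula. There $mu_x$ is constant in $x$. It vanishes, because $\int u_x\,dx=0$.

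Thus $u$ is constant on $(0,6\pi)\times\omega_0$. As in \eqref{eq:equi}, the energy density of $u_j$ tends to zero in $L^1_{\rm loc}((0,6\pi)\times\omega_0)$. Divide \eqref{eq:transport} by $\eps_j^2$ and integrate along characteristics issued from the strip $(2h,3h)$. This shows that the density also tends to zero in $L^1(J\times\omega_1)$, which contradicts the lower bound on the energy of $u_j$.
\end{proof}

\section{Sharp threshold: the heat flow case}\label{sec:heat}

\begin{proof}[Proof of Theorem \ref{THM-heat}]
For $f\in L^2_{t,x}$, the local theory of the forced heat flow in $C_tH^1\cap L^2_tH^2$ is classical. The nonlinearity is subcritical, since
\[
\big\||\phi_x|^2\big\|_{L^2}\le C\|\phi_x\|_{L^2}^{3/2}\|\phi_x\|_{H^1}^{1/2}.
\]
Existence, continuation and continuous dependence for the closed-loop system follow as in Appendix \ref{app}. The argument of Section \ref{sec:obs} therefore applies unchanged, and only the analogue of Theorem \ref{thm:C} remains.

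Write $G(\phi)=G(\phi,0)$ and use the feedback $F(\phi,0)$. The closed-loop system and its dissipation are
\[
m\phi_t=\mathcal T(\phi):=D_x(m\phi_x)-\tfrac12P(\phi)g,\qquad \frac{d}{dt}G(\phi)=-2\int\frac{|\mathcal T(\phi)|^2}{m}.
\]
It suffices to prove that $\|\mathcal T(\phi)\|_{L^2}^2\ge\kappa\,G(\phi)$ for $\phi\in H^2$ with $G(\phi)\le c'$, where $\kappa=\kappa(c')>0$. Suppose that $\|\mathcal T(\phi_j)\|^2_{L^2}=o(G(\phi_j))$ along a sequence with $0<G(\phi_j)\le c'$.

If $G(\phi_j)$ has a positive limit, we use that $m\,\partial_x\phi_j$ is bounded in $W^{1,1}$. A subsequence converges in $H^1$ to a nonconstant solution of \eqref{eq:EL}, contrary to (G3).

If $G(\phi_j)\to0$, then $g=0$ and $m$ is fixed. Testing $\mathcal T(\phi_j)$ against $\phi_j-\phi_j(0)$ gives
\[
E\le C\|\mathcal T(\phi_j)\|_{L^2}E^{1/2}+CE^{3/2},\qquad E=E(\phi_j,0).
\]
Since $E$ is comparable to $G(\phi_j)$, this is again a contradiction.
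\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:wp}}\label{app}

Write $\Box=\partial_t^2-\partial_x^2$. For $T\le1$, let
\[
\|\phi\|_T:=\|\phi[0]\|_{H^1\times L^2}+\|\Box\phi\|_{L^1(0,T;L^2)}.
\]
This norm controls that of $C([0,T];H^1\times L^2)$. Integrating $(\partial_t\mp\partial_x)\phi_\pm=\Box\phi$ along characteristics gives $|\phi_\pm(t,x)|\le k_\pm(x\pm t)$, with $\|k_\pm\|_{L^2}\le C\|\phi\|_T$. This yields the usual null form estimate
\begin{equation}\label{eq:null}
\big\||\phi_+||\tilde\phi_-|\big\|_{L^1(0,T;L^2)}\le CT^{1/2}\|\phi\|_T\|\tilde\phi\|_T .
\end{equation}

Let $\varpi\in C_c^\infty(\R^D;\R^D)$ equal the nearest-point projection near $N$. Then $P=d\varpi$ on $N$, and $A=d^2\varpi$ on tangent vectors. Let $f\in L^\infty(0,T;L^2)$. By \eqref{eq:null}, the equation
\[
\Box\phi=d^2\varpi(\phi)(\phi_+,\phi_-)+d\varpi(\phi)f
\]
is solved by contraction, for a time $T$ that depends only on bounds for the data and for $f$. Two solutions satisfy
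\begin{equation}\label{eq:lip}
\|\phi-\tilde\phi\|_T\le C\big(\|\phi[0]-\tilde\phi[0]\|_{H^1\times L^2}+\|f-\tilde f\|_{L^1(0,T;L^2)}\big).
\end{equation}

If $\phi[0]\in\HH$, then $z:=\phi-\varpi(\phi)$ has zero initial data. Since $P^2=P$ and $PA=0$, for short times we have
\[
|\Box z|\le C\big(|z|(|f|+|\phi_+||\phi_-|)+|z_+||\phi_-|+|\phi_+||z_-|\big).
\]
So $\|z\|_T\le CT^{1/2}\|z\|_T$, and $z=0$ for small $T$. Thus $\phi$ solves \eqref{eq:wm}.

Conversely, let $\phi[\cdot]\in C([0,T];\HH)$ be any weak solution of \eqref{eq:wm}. Then $\Box\phi\in L^1_{t,x}$, so $\phi_\pm$ is absolutely continuous on almost every characteristic. As $A$ is normal, \eqref{eq:transport} follows. It gives $|\phi_\pm|\le k_\pm(x\pm t)$ with $k_\pm\in L^2$, and hence $\|\phi\|_T<\infty$. This proves uniqueness.

Finally, by \eqref{eq:lip} and admissibility, $f\mapsto F(t,\phi[t])$ is a contraction on a ball of $L^\infty(0,T;L^2)$. The time $T$ depends only on a bound for the initial energy, and the fixed point depends on the data in a Lipschitz way. Iterating this local result gives the remaining assertions. \qed

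\begin{thebibliography}{99}

\bibitem{Coron90} J.-M. Coron, A necessary condition for feedback stabilization, {\it Systems Control Lett.} 14 (1990), 227--232.

\bibitem{CKX} J.-M. Coron, J. Krieger and S. Xiang, Global controllability and stabilization of the wave maps equation from a circle to a sphere, arXiv:2307.08329.

\bibitem{CKX2} J.-M. Coron, J. Krieger and S. Xiang, Wave maps from circle to Riemannian manifold: global controllability is equivalent to homotopy, arXiv:2509.12779.

\bibitem{CX} J.-M. Coron and S. Xiang, Global controllability to harmonic maps of the heat flow from a circle to a sphere, arXiv:2402.08990.

\bibitem{Hir} M. W. Hirsch, {\it Differential Topology}, Springer, 1976.

\bibitem{JM} W. Jongeneel and E. Moulay, {\it Topological Obstructions to Stability and Stabilization: History, Recent Advances and Open Problems}, Springer, 2023.

\bibitem{KR} D. E. Koditschek and E. Rimon, Robot navigation functions on manifolds with boundary, {\it Adv. in Appl. Math.} 11 (1990), 412--442.

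\bibitem{KX} J. Krieger and S. Xiang, Semi-global controllability of a geometric wave equation, arXiv:2205.00915.

\bibitem{Kv} M. D. Kvalheim, Obstructions to asymptotic stabilization, arXiv:2205.07840.

\bibitem{LF} L. A. Lyusternik and A. I. Fet, Variational problems on closed manifolds, {\it Dokl. Akad. Nauk SSSR} 81 (1951), 17--18.

\bibitem{Maz} B. Mazur, Stable equivalence of differentiable manifolds, {\it Bull. Amer. Math. Soc.} 67 (1961), 377--384.

\bibitem{Mil59} J. Milnor, On spaces having the homotopy type of a CW-complex, {\it Trans. Amer. Math. Soc.} 90 (1959), 272--280.

\bibitem{Mil} J. Milnor, {\it Morse Theory}, Princeton University Press, 1963.

\bibitem{Sta} J. Stallings, The piecewise-linear structure of Euclidean space, {\it Proc. Cambridge Philos. Soc.} 58 (1962), 481--488.

\bibitem{Str} M. Struwe, Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality, {\it Comm. Pure Appl. Math.} 52 (1999), 1179--1188.

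\bibitem{TA} M. Takegaki and S. Arimoto, A new feedback method for dynamic control of manipulators, {\it J. Dyn. Syst. Meas. Control} 103 (1981), 119--125.

\bibitem{Zua} E. Zuazua, Exact controllability for semilinear wave equations in one space dimension, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993), 109--129.

\end{thebibliography}
\end{document}
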